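# Every separable unital Banach algebra is the Calkin algebra of a reflexive space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every separable unital Banach algebra is isometrically isomorphic to $\mathcal B(X)/\mathcal K(X)$ for a separable reflexive Banach space $X$. Separability is the exact threshold: in ZFC there is a unital Banach algebra of density $\aleph_1$ that is not the Calkin algebra of any Banach space. The construction also gives a reflexive space with a basis such that every operator from any closed subspace into the space is a multiple of the inclusion plus a compact operator. This solves the reflexive and the hereditary scalar-plus-compact problems.

## 1. Introduction

The scalar field $\mathbb K$ is $\mathbb R$ or $\mathbb C$, and units have norm one. The *Calkin algebra* of a Banach space $X$ is $\operatorname{Cal}(X)=\mathcal B(X)/\mathcal K(X)$. The realization problem, recorded in Tarbard's thesis [T], asks which unital Banach algebras are Calkin algebras.

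### Previous results

Argyros and Haydon [AH] realized the scalar field, by constructing a space on which every operator is scalar-plus-compact. Later realizations include:

- $\ell_1(\mathbb N_0)$, by Tarbard [T];
- certain algebras of diagonal operators, by Motakis, Puglisi and Tolias [MPT];
- $C(K)$ for every compact metric space $K$, by Motakis [M];
- infinite-dimensional reflexive algebras, by Motakis and Pelczar-Barwacz [MPB];
- the unitization of $\mathcal K(c_0)$, by Motakis and Puglisi [MP].

The most general results known to me are those of Liu and Shen. They realize bounded inverse limits of sequences of finite-dimensional algebras with metric quotient bonding maps [LS1], and triangular algebras whose radical is the dual of a separable space [LS2]. Their classes contain some nonseparable algebras. None of the classes above contains an infinite-dimensional simple algebra. Motakis [M, Problems 3 and 4], partly following N. C. Phillips, asked about semigroup algebras and about noncommutative $C^*$-algebras such as $\mathcal O_n$ and $C^*(\mathbb F_2)$.

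In the negative direction, Horváth and Kania [HK] found algebras that are not Calkin algebras of separable spaces. A. and P. Acuaviva [AA, Problem 2] gave the first algebras that are not Calkin algebras of any space. Their examples have densities $\mathfrak c^+$ and $\beth_\omega$.

Argyros and Haydon left open whether a *reflexive* space can have the scalar-plus-compact property. A related question is the "multiple of the inclusion plus compact" problem (see [G, AS]): does every infinite-dimensional space $X$ have a subspace $Y$ and an operator $Y\to X$ that is not of this form? The scalar-plus-compact spaces of [AH] and [AM2] have such subspaces [AM2, Remark 6.12]. The closest reflexive result known to me is the space of Argyros and Motakis [AM1]. On it, every operator is a scalar plus a strictly singular operator, and the product of two strictly singular operators is compact.

### New results

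**Theorem A.** For every separable unital Banach algebra $A$ there is a separable reflexive Banach space $X$ such that $\operatorname{Cal}(X)$ is isometrically isomorphic to $A$ as a unital Banach algebra.

This covers every separable unital $C^*$-algebra, the disc algebra, and $\ell_1(S)$ for every countable monoid $S$.

**Theorem B.** There is an infinite-dimensional reflexive space $\mathfrak X$ with a Schauder basis such that, for every closed subspace $Y\subset\mathfrak X$, every bounded operator $Y\to\mathfrak X$ is a scalar multiple of the inclusion plus a compact operator.

**Theorem C.** There is a unital Banach algebra of density $\aleph_1$ that is not isomorphic, as a Banach algebra, to the Calkin algebra of any Banach space.

### Method and credits

We do not use the Bourgain–Delbaen method. The norm is defined by a norming set of mixed Tsirelson type. It uses Maurey–Rosenthal coding [MR] in the manner of Gowers and Maurey [GM1]. It also uses saturation under constraints, due to Odell and Schlumprecht [OS], in the increasing-weights form of [AM3].

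The main new point is the choice of weights. In an operation $\theta_j\sum_{r\le n_j}f_r$, the total mass $\theta_jn_j$ usually grows very fast with $j$. Here it at most doubles at each step. Every functional of high level is therefore at most twice a long average of successive norming functionals. As a result, *all* bounded block sequences satisfy estimates that usually hold only for rapidly increasing sequences. This is why we obtain compactness rather than strict singularity.

To introduce $A$, we close the norming set under a family of operators, as in [GM2]. As in [M], only a dense subalgebra acts on the space. The second ingredient is a module over this subalgebra with a commuting compact approximate identity. Its construction adapts an idea of Willis [W].

Sections 2–4 construct an ambient space and prove Theorem B. Sections 5–6 prove Theorem A, and Section 7 proves Theorem C.

## 2. The ambient space

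We write $\mathbb N=\{1,2,\dots\}$, $\max\emptyset=0$ and $\min\emptyset=\infty$. Finitely supported sequences $v_1,v_2,\dots$ are *successive* if $\max\operatorname{supp}v_q<\min\operatorname{supp}v_r$ whenever $q<r$. Zero terms are allowed.

### The algebra and the fibres

Fix a separable unital Banach algebra $A$. Let $\mathbb F$ be $\mathbb Q$ or $\mathbb Q+i\mathbb Q$, according to $\mathbb K$. Let $R\subset A$ be a countable dense unital $\mathbb F$-subalgebra, and enumerate
$$\{r\in R:\|r\|<1\}=\{s_1,s_2,\dots\}.$$
Let $G_k$ be the set of all finite products of $s_1,\dots,s_k$, including $1$. These monoids have the following compactness property.

**(2.1)** *For each $k$ there is $k'$ such that, for every $\varepsilon>0$, all but finitely many $w\in G_k$ have the form $w=cw'$ with $c\in\mathbb Q\cap(0,\varepsilon)$ and $w'\in G_{k'}$.*

Indeed, take a rational $\rho$ with $\max_{i\le k}\|s_i\|<\rho<1$, and take $k'$ with $s_i/\rho\in G_{k'}$ for $i\le k$. A product of $\ell$ generators of $G_k$ then lies in $\rho^\ell G_{k'}$.

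A *system of fibres* is a sequence of nonzero separable Banach spaces $(Z_k,\|\cdot\|_k)$, each with a unital $\mathbb F$-algebra homomorphism $R\to\mathcal B(Z_k)$, such that $G_k$ acts on $Z_k$ by contractions. Fix such a system. For Theorem B we will take $A=Z_k=\mathbb K$.

The algebra $R$ acts coordinatewise on finitely supported sequences $x=(x(k))$ with $x(k)\in Z_k$. A *functional* will mean a finitely supported sequence $f=(f(k))$ with $f(k)\in Z_k^*$. We write $(f\cdot r)(x)=f(rx)$, and $Ef$ for the restriction of $f$ to an interval $E\subset\mathbb N$.

Choose countable weak\*-dense sets $D_k\subset B_{Z_k^*}$ with $0\in D_k$ and $D_k\cdot G_k\subset D_k$. Let $\mathcal Q$ be the countable set of functionals whose $k$-th coordinate is a rational multiple of an element of $D_k$, for every $k$.

### Parameters

Put $n_j=2^{2^j}$ for $j\ge1$. Then
$$n_{j+1}=n_j^2,\qquad j/n_j\le 1/4,\qquad j^2\le n_j .$$
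Choose integers $a_j$ such that
$$1\le a_j\le j,\qquad a_j\le a_{j+1}\le2a_j,\qquad a_j=j\ \text{ infinitely often},\qquad \liminf_j a_j/j=0 .$$
To do so, alternate long stretches on which $a_j$ is constant with stretches on which $a_{j+1}=\min(2a_j,j+1)$.

Choose an infinite set $M\subset\{j:a_j=j\}$ such that $j\ge i^2$ whenever $i<j$ belong to $M$. Finally, choose an injection $\sigma$ from the set of tuples $(p,g_1,\dots,g_l)$, with $p\in\mathbb N$, $l\ge0$ and $g_q\in\mathcal Q$, into $M$. We require that $\sigma(p,g_1,\dots,g_l)$ exceed $p$ and every $\max\operatorname{supp}g_q$.

### The norming set

We define sets $W^j\subset\mathcal Q$ for $j\in\mathbb N\cup\{\infty\}$, and write $W$ for their union. Elements of $W^j$ are said to have *level* $j$. A functional may have several levels.

A sequence $(f_r)$ is *fast* if it is successive and $f_r\in W^{i_r}$, where $i_r>\max\operatorname{supp}f_q$ for all $q<r$.

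Let $W^\infty$ consist of the elements of $D_k$ placed at coordinate $k$, for $k\in\mathbb N$. Let $(W^j)_{j\in\mathbb N}$ be the smallest family satisfying the following two rules.

**(R)** If $(f_r)_{r\le d}$ is fast and $0\le d\le n_j$, then
$$\frac{a_j}{n_j}\sum_{r\le d}f_r\in W^j .$$

**(S)** Suppose that $p\in\mathbb N$, that $g_1,\dots,g_d$ are successive, and that $g_l\in W^{\sigma(p,g_1,\dots,g_{l-1})}$ for each $l$. Let $F\subset\{1,\dots,d\}$ be an interval with $|F|\le n_j$, let $E\subset\mathbb N$ be a nonempty interval, and let $w\in G_{\min E}$. Then
$$\frac{j}{n_j}\sum_{l\in F}(Eg_l)\cdot w\in W^j .$$

Both rules stay within $\mathcal Q$. We call their outputs *regular* and *special*, respectively.

**Lemma 1.**

(a) If $f\in W^j$, $E$ is a nonempty interval and $w\in G_{\min E}$, then $(Ef)\cdot w\in W^j$.

(b) Let $f\in W^j$ with $j<\infty$. Put $c_i=a_i$ for all $i$ if $f$ is obtained by (R), and $c_i=i$ for all $i$ if it is obtained by (S). Then
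$$f=\frac{c_j}{n_j}\sum_{r\le d}f_r$$
with $d\le n_j$ and $(f_r)$ fast. Moreover, $\frac{c_i}{n_i}\sum_{r\in F}f_r\in W^i$ for every $i\in\mathbb N$ and every interval $F\subset\{1,\dots,d\}$ with $|F|\le n_i$.

*Proof.* (a) This is clear for $W^\infty$. For (R) it follows by induction, because the operation does not enlarge supports and so preserves fast sequences. For a special functional with data $E_0,w_0$, the result is either zero or the special functional with data $E_0\cap E$ and $w_0w\in G_{\min(E_0\cap E)}$.

(b) The summands in (S) form a fast sequence, by (a) and the growth of $\sigma$. The rest follows directly from the two rules. ∎

Let $\mathfrak X$ be the completion of the finitely supported vectors under
$$\|x\|=\sup_{f\in W}|f(x)| .$$
Every coordinate of an element of $W$ has norm at most one, so
$$\sup_k\|x(k)\|_k\le\|x\|\le\sum_k\|x(k)\|_k .$$
By Lemma 1(a), the interval projections $P_E$ are contractions. Thus $(Z_k)$ is a Schauder decomposition of $\mathfrak X$. Write $P_n=P_{[1,n]}$ and $P_0=0$. The same lemma gives
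$$\|wx\|\le\|x\|\qquad\text{if } w\in G_k \text{ and } \operatorname{supp}x\subset[k,\infty).\tag{2.2}$$
Hence each $s_i$, and therefore each $r\in R$, acts boundedly on $\mathfrak X$.

## 3. Block estimates and compactness

**Lemma 2.** Let $x_1,\dots,x_N$ be successive vectors of norm at most one, with $N\le n_j$ and supports in $[j,\infty)$. Put $x=\sum_kx_k$, and let $f\in W^i$.

(a) If $i>j$, then $|f(x)|\le4$.

(b) If $i\le j$, then $|f(x)|\le\frac{c_i}{n_i}\|x\|+4c_i$, with $c_i$ as in Lemma 1(b).

(c) $\|x\|\le6j$.

*Proof.* (a) The case $i=\infty$ is clear. Otherwise put $q=n_{i-1}\ge N$. Divide the at most $q^2$ summands of $f$ into $q$ consecutive groups of size at most $q$. By Lemma 1(b),
$$f=\frac{c_i}{c_{i-1}}\cdot\frac1q\sum_{s=1}^qg_s$$
with successive $g_s\in W^{i-1}$. Both $(g_s)$ and $(x_k)$ are successive, so at most $q+N\le2q$ of the numbers $g_s(x_k)$ are nonzero. Each has modulus at most one, and $c_i/c_{i-1}\le2$.

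(b) Write $f$ as in Lemma 1(b). If some summand is nonzero at $x$, the first such summand has modulus at most $\|x\|$ there, and its support meets $[j,\infty)$. All later summands therefore have level greater than $j$. Apply (a) to each of them.

(c) By (a) and (b), $\|x\|\le\|x\|/4+4j$. ∎

Since $j/n_j\to0$, we obtain the following consequence.

**(3.1)** *A bounded sequence $(x_k)$ in $\mathfrak X$ with $\|P_nx_k\|\to0$ for every $n$ is weakly null.*

Otherwise, a subsequence and a small perturbation give a bounded successive sequence $(u_k)$ and $\phi\in\mathfrak X^*$ with $\operatorname{Re}\phi(u_k)\ge1$ for all $k$. Averaging $n_j$ late terms contradicts Lemma 2(c).

A *test sequence* is a sequence $f_k\in W^{i_k}$ with $i_k\to\infty$ and $\min\operatorname{supp}f_k\to\infty$. The value $i_k=\infty$ is allowed. Test sequences converge to zero pointwise on $\mathfrak X$.

**Lemma 3.** Let $B\subset\mathfrak X$ be bounded, and put $|f|_B=\sup_{x\in B}|f(x)|$. If $|f_k|_B\to0$ for every test sequence, then $\sup_{x\in B}\|x-P_nx\|\to0$.

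*Proof.* By Lemma 1(a),
$$\rho_n:=\sup_{x\in B}\|x-P_nx\|=\sup\{|f|_B:f\in W,\ \operatorname{supp}f\subset(n,\infty)\}.$$
These numbers decrease to a limit $\rho$. Choose $f_n\in W^{i_n}$ supported in $(n,\infty)$ with $|f_n|_B\to\rho$. If $i_n\to\infty$, then $\rho=0$.

Otherwise $i_n=j<\infty$ for infinitely many $n$. For these $n$, decompose $f_n$ by Lemma 1(b) and discard the zero summands. Every summand after the first has level greater than $n$ and support in $(n,\infty)$. By hypothesis, the largest value of $|\cdot|_B$ on these later summands tends to zero. There are at most $n_j$ of them, so $|f_n|_B\le\rho_n/4+o(1)$. Thus $\rho\le\rho/4$, and $\rho=0$. ∎

Call a closed subspace $Y\subset\mathfrak X$ *admissible* if $P_n|_Y$ is compact for every $n$. A *test pair* in $Y$ is a sequence $(x_k,f_k)$ such that $x_k\in B_Y$, $\|P_nx_k\|\to0$ for every $n$, and $(f_k)$ is a test sequence. By (3.1), the vectors of a test pair are weakly null.

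**Lemma 4.** Let $Y$ be admissible.

(a) $Y$ is reflexive.

(b) Let $S:Y\to\mathfrak X$ be bounded, with every $P_nS$ compact. If $f_k(Sx_k)\to0$ for every test pair in $Y$, then $S$ is compact.

*Proof.* (a) We first show that a series $\sum z_k$, with $z_k\in Z_k$, converges in $\mathfrak X$ whenever its partial sums are bounded.

If it does not, there are successive finite intervals $I_m$ such that the vectors $u_m=\sum_{k\in I_m}z_k$ are bounded and bounded away from zero. Apply Lemma 3 to $\{u_m:m\in\mathbb N\}$, and restrict the resulting functionals to the appropriate intervals. After passing to a subsequence, we obtain a fast sequence $(f_m)$ with $\operatorname{supp}f_m\subset I_m$ and $f_m(u_m)\to c\ne0$. The functional $\frac{a_j}{n_j}\sum_{m\le n_j}f_m\in W$ takes the value $a_j(c+o(1))$ on all sufficiently long partial sums. Since $a_j\to\infty$, this is a contradiction.

Now let $(x_k)$ be bounded in $Y$. Pass to a subsequence along which $P_nx_k$ converges in norm for every $n$. By the preceding paragraph, there is $x\in\mathfrak X$ such that these limits are $P_nx$. By (3.1), $x_k\to x$ weakly, and hence $x\in Y$. The Eberlein–Šmulian theorem gives reflexivity.

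(b) By Lemma 3 applied to $S(B_Y)$, it suffices to show that $f_k(Sx_k)\to0$ for every test sequence $(f_k)$ and arbitrary $x_k\in B_Y$. Indeed, this gives $\|S-P_nS\|\to0$.

Every subsequence has a further subsequence along which $x_k\to x$ weakly for some $x\in B_Y$. By admissibility, $((x_k-x)/2,f_k)$ is then a test pair. Thus $f_k(S(x_k-x))\to0$. Also $f_k(Sx)\to0$. ∎

## 4. Rigidity

Let $Y\subset\mathfrak X$ be a closed subspace, and let $T:Y\to\mathfrak X$ be bounded. Define $\mathcal C(T)$ to be the set of $(\psi,t)\in B_{A^*}\times\mathbb K$ for which some test pair in $Y$ satisfies
$$f_k(rx_k)\to\psi(r)\quad\text{for all } r\in R,\qquad f_k(Tx_k)\to t .$$
We say that this test pair *represents* $(\psi,t)$. We will use three elementary facts.

1. Every test pair has a subsequence representing a point of $\mathcal C(T)$. The limits exist along a diagonal subsequence. By (2.2), $|\psi(s_i)|\le1$ for all $i$, so the $\mathbb F$-linear map $\psi$ extends to an element of $B_{A^*}$.
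2. The set $\mathcal C(T)$ contains $(0,0)$ and is closed under multiplication by scalars of modulus at most one.
3. The set $\mathcal C(T)$ is compact when $B_{A^*}$ has the weak\* topology. Indeed, $|t|\le\|T\|$, this topology is that of pointwise convergence on the countable set $R$, and a diagonal choice of test pairs proves closedness.

**Proposition 5.** If $(\psi_\nu,t_\nu)\in\mathcal C(T)$ for $\nu=1,\dots,4$ and $\sum_\nu\psi_\nu=0$, then $\sum_\nu t_\nu=0$.

*Proof.* Put $t=\frac14\sum_\nu t_\nu$. For each $m$ we will find a vector in $Y$ of norm $O(a_m)$ whose image has norm at least $m|t|-1$.

**Step 1: interleaving.** Let $\nu(k)\in\{1,2,3,4\}$ be congruent to $k$ modulo $4$. Fix test pairs representing the four points. Recursively choose a sufficiently late term $(x_k,f_k)$ of the $\nu(k)$-th test pair, and then a sufficiently long nonempty finite interval $I_k$ immediately following $I_{k-1}$. With $u_k=P_{I_k}x_k$, we can arrange that
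$$(f_k)\text{ is fast},\qquad \operatorname{supp}f_k\subset I_k,\qquad \sum_k\|x_k-u_k\|\le1,\tag{4.1}$$
$$\sum_k|f_k(Tx_k)-t_{\nu(k)}|+\sum_{k\ne k'}|f_k(Tx_{k'})|\le1,\tag{4.2}$$
$$f_k(ru_k)-\psi_{\nu(k)}(r)\to0\qquad(r\in R).\tag{4.3}$$
For (4.2), we use that the vectors of a test pair are weakly null and its functionals are pointwise null. For (4.3), note that $f_k(ru_k)=f_k(rx_k)$.

The convergence in (4.3) is uniform on each $G_q$. To see this, take $q'$ from (2.1). If $w=cw'$ with $w'\in G_{q'}$, and $k\ge q'$, then (2.2) gives
$$|f_k(wu_k)-\psi_{\nu(k)}(w)|\le2c .$$
For a given $\varepsilon$, we can take $c<\varepsilon$ for all but finitely many $w\in G_q$. The remaining $w$ are handled by (4.3).

**Step 2: pairs of a prescribed level.** Let $j\in M$, and let $F\subset[j,\infty)$ be an interval with $|F|=n_j$. Put
$$y_{j,F}=\frac1j\sum_{k\in F}u_k,\qquad g_{j,F}=\frac j{n_j}\sum_{k\in F}f_k .$$
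Since $a_j=j$, we have $g_{j,F}\in W^j$. Lemma 2 gives $\|y_{j,F}\|\le6$ and
$$|f(y_{j,F})|\le\frac{10}{\min(i,j)}\qquad(f\in W^i,\ i\in M,\ i\ne j).\tag{4.4}$$
Indeed, for $i>j$ the bound is $4/j$. For $i<j$ it is $6i/n_i+4i/j\le10/i$.

Each residue modulo $4$ occurs equally often in $F$, and
$$g_{j,F}(wy_{j,F})=\frac1{n_j}\sum_{k\in F}f_k(wu_k).$$
Since $\sum_\nu\psi_\nu=0$, Step 1 shows that, for fixed $j$ and $q$,
$$\sup_{w\in G_q}|g_{j,F}(wy_{j,F})|\to0\qquad\text{as }\min F\to\infty .\tag{4.5}$$

**Step 3: a coded sequence.** Fix $m\in\mathbb N$, and put $N=n_m$ and $p=10N^2$. For $l=1,\dots,N$, recursively set
$$j_l=\sigma(p,g_1,\dots,g_{l-1}),\qquad y_l=y_{j_l,F_l},\qquad g_l=g_{j_l,F_l},\qquad H_l=\bigcup_{k\in F_l}I_k .$$
Here $F_l\subset[j_l,\infty)$ is an interval of length $n_{j_l}$ lying after $F_{l-1}$. By (4.5), we can choose it so late that
$$|g_l(wy_l)|\le1/N\qquad(l\ge2,\ w\in G_{\max H_{l-1}}).\tag{4.6}$$
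The intervals $H_l$ are successive, and $H_l$ contains the supports of $y_l$ and $g_l$. Put $z=\sum_{l\le N}y_l$. Its support lies in $(p,\infty)$.

**Step 4: $\|z\|\le32a_m$.** Apply Lemma 2 to the vectors $y_l/6$, with $j=m$. A functional of level greater than $m$ has modulus at most $24$ at $z$. A regular functional of level at most $m$ has modulus at most $\|z\|/4+24a_m$ at $z$.

It remains to consider a special functional of level $i\le m$:
$$f=\frac i{n_i}\sum_{r\in F}\phi_r,\qquad \phi_r=(Eg'_r)\cdot w\in W^{i_r},\qquad i_r=\sigma(p',g'_1,\dots,g'_{r-1}).$$
Here $|F|\le N$ and $w\in G_{\min E}$. We may assume that there is a first index $r_0\in F$ with $\phi_{r_0}(z)\ne0$. We have $|\phi_{r_0}(z)|\le\|z\|$, and $i_r>p$ for $r>r_0$. We estimate the numbers $\phi_r(y_l)$ with $r>r_0$.

If $i_r\ne j_l$, then $|\phi_r(y_l)|\le10/p$ by (4.4). There are at most $N^2$ such pairs, so they contribute at most $1$ in total.

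If $i_r=j_l$, injectivity of $\sigma$ gives $r=l$ and $g'_q=g_q$ for all $q<l$. Call such an index $l$ *matched*. For every matched $l$ except the largest, it follows that $g'_l=g_l$, and so
$$\phi_l(y_l)=g_l(P_Ewy_l).$$
Set aside the largest matched index, and also the first and last indices $l\le N$ for which $H_l$ meets $E$. These contribute at most $3\cdot6=18$.

For any other matched $l$, there are two possibilities. If $H_l$ misses $E$, then $\phi_l(y_l)=0$. Otherwise $E$ meets both $H_{l-1}$ and $H_{l+1}$. Then $H_l\subset E$ and $w\in G_{\max H_{l-1}}$, so $|\phi_l(y_l)|\le1/N$ by (4.6). These indices contribute at most $1$ in total. Therefore
$$|f(z)|\le\tfrac14(\|z\|+20).$$

In all cases $|f(z)|\le\|z\|/4+24a_m$. Taking the supremum over $W$ gives $\|z\|\le32a_m$.

**Step 5: conclusion.** Put
$$\tilde z=\sum_{l\le N}\frac1{j_l}\sum_{k\in F_l}x_k\in Y,\qquad g=\frac mN\sum_{l\le N}g_l .$$
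By (4.1), $\|\tilde z-z\|\le1$. By (S), $g\in W^m$.

Expand $g(T\tilde z)$ in the numbers $f_k(Tx_{k'})$. All coefficients lie in $[0,1]$, and the coefficient of $f_k(Tx_k)$ for $k\in F_l$ is $m/(Nn_{j_l})$. Thus (4.2) gives $|g(T\tilde z)-mt|\le1$. Consequently
$$m|t|\le1+\|T\|(32a_m+1)\qquad\text{for every }m .$$
Since $\liminf a_m/m=0$, we conclude that $t=0$. ∎

### Proof of Theorem B

Take $A=Z_k=\mathbb K$ and $R=\mathbb F$. Then $\mathfrak X$ has a Schauder basis, and every closed subspace is admissible. By Lemma 4(a), $\mathfrak X$ is reflexive.

Let $Y$ be an infinite-dimensional closed subspace with inclusion $\iota$, and let $T:Y\to\mathfrak X$ be bounded. Identify $A^*$ with $\mathbb K$. Since $\iota$ is not compact, Lemma 4(b) gives a test pair with $f_k(x_k)\not\to0$. Hence there is $(\psi_0,t_0)\in\mathcal C(T)$ with $\psi_0\ne0$. Put $\lambda=t_0/\psi_0$.

For any $(\psi,t)\in\mathcal C(T)$, apply Proposition 5 to $\psi\cdot(\psi_0,t_0)$, $-\psi_0\cdot(\psi,t)$ and two copies of $(0,0)$. This gives $t=\lambda\psi$. Passing to subsequences, we see that $f_k((T-\lambda\iota)x_k)\to0$ for every test pair in $Y$. By Lemma 4(b), $T-\lambda\iota$ is compact. ∎

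## 5. A module with a compact approximate identity

We return to a general $A$. Write $L_1=L_1[0,1]$, and let $L_1(A)$ be the corresponding Bochner space. The algebra $R$ acts on $L_1(A)$ by left multiplication. For $0<t<1/2$ put
$$(V_tz)(u)=\frac1t\int_t^{2t}z(u-v)\,dv\qquad(0\le u\le1),$$
where functions vanish at negative arguments. We use the same notation on $L_1$.

These convolution operators commute with one another and with $R$. On $L_1$, they are compact by the Kolmogorov–Riesz criterion, and they converge strongly to the identity as $t\to0$.

**Lemma 6.** There is a linear subspace $Z\subset L_1(A)$, invariant under $R$ and all $V_t$, with complete separable norms $|\cdot|_k$ for $k\in\mathbb N$, such that:

(a) $\|z\|_{L_1(A)}\le|z|_k\le|z|_1\le k|z|_k$;

(b) $\zeta\otimes1\in Z$ and $|\zeta\otimes1|_k=\|\zeta\|_{L_1}$ for every $\zeta\in L_1$;

(c) the elements of $G_k$ and the operators $V_t$ are contractions for $|\cdot|_k$;

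(d) each $V_t$ is compact on $Z$, and $V_t\to I$ strongly on $Z$ as $t\to0$.

*Proof.* Put $G=\bigcup_kG_k$. For $w\in G$, let $\eta(w)=\min\{m:w\in G_m\}$, and set
$$\eta_k(w)=\begin{cases}1,&\eta(w)\le k,\\ \eta(w),&\eta(w)>k.\end{cases}$$
Then $1\le\eta_k\le\eta_1=\eta\le k\eta_k$. Also
$$\eta_k(gw)\le\eta_k(w)\qquad(g\in G_k),\tag{5.1}$$
because $\eta(gw)\le\max(k,\eta(w))$. Define
$$|z|_k=\inf\Big\{\sum_{w\in G}\int_0^1|\zeta_w(u)|\,\eta_k(w)^{1-u}\,du\ :\ z=\sum_{w\in G}\zeta_w\otimes w\Big\}.$$
A representation with finite cost converges absolutely in $L_1(A)$. Let $Z=\{z:|z|_1<\infty\}$.

With the norm $|\cdot|_1$, the space $Z$ is the quotient of
$$\mathcal L=\Big(\bigoplus_{w\in G}L_1\big(\eta(w)^{1-u}du\big)\Big)_{\ell_1}$$
by the kernel of the contractive summation map $q:\mathcal L\to L_1(A)$. So $Z$ is complete and separable. Assertions (a) and (b) follow from the definition, and (5.1) shows that $G_k$ acts contractively for $|\cdot|_k$. In particular, $Z$ is $R$-invariant.

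For $H\ge1$, a change of variables gives
$$\int_0^1|V_t\zeta(u)|\,H^{1-u}\,du\le H^{-t}\int_0^1|\zeta(u)|\,H^{1-u}\,du .\tag{5.2}$$
This completes the proof of (c). Strong convergence holds on finite sums of elementary tensors $\zeta\otimes w$, and hence on $Z$.

For compactness, consider the restriction of $V_tq:\mathcal L\to Z$ to the $w$-th summand. It is the compact operator $\zeta\mapsto(V_t\zeta)\otimes w$. By (5.2), its norm is at most $\eta(w)^{-t}$.

Given $\varepsilon>0$, choose $k$ with $k^{-t}<\varepsilon$. The norm is then less than $\varepsilon$ for $w\notin G_k$. By (2.1), all but finitely many $w\in G_k$ equal $cw'$ with $w'\in G_{k'}$ and $c<\varepsilon/k'$. For these $w$,
$$|(V_t\zeta)\otimes w|_1=|(cV_t\zeta)\otimes w'|_1\le ck'\|\zeta\|_{L_1}\le\varepsilon\|\zeta\|_{L_1}.$$
So only finitely many restrictions have norm greater than $\varepsilon$. Since $\mathcal L$ is an $\ell_1$-sum, $V_tq$ is a norm limit of compact operators. Since $q$ is a quotient map onto $Z$, the operator $V_t$ is compact. ∎

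## 6. Proof of Theorem A

Let $Z_k$ be $Z$ with the norm $\|z\|_k=4^k|z|_k$. This is a system of fibres, and
$$2^k|z|_1\le\|z\|_k\le4^k|z|_1 .\tag{6.1}$$
Let $\mathfrak X$ be the associated space from Section 2.

### The subspace $X$

Put $e_0=0$ and $\varepsilon_n=8^{-n}$. Recursively choose a Rademacher function $\zeta_n$, and then $e_n=V_{t_n}$ with $t_n<1/(2n)$, so that
$$\|e_m\zeta_n\|_{L_1}\le\varepsilon_n\quad(m<n),\qquad \|(I-e_n)\zeta_m\|_{L_1}\le\varepsilon_n\quad(m\le n),\tag{6.2}$$
$$|(I-e_n)e_mz|_1\le\varepsilon_n|z|_1\qquad(m<n,\ z\in Z).\tag{6.3}$$
The first choice is possible because the Rademacher sequence is weakly null in $L_1$ and the earlier $e_m$ are compact. The second is possible because $V_t\to I$ uniformly on compact sets.

Put $\Delta_k=e_k-e_{k-1}$ and
$$Z^\circ=\Big\{z\in Z:\sum_k\|\Delta_kz\|_k<\infty\Big\},\qquad Jz=(\Delta_kz)_k\in\mathfrak X\quad(z\in Z^\circ).$$
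**Define $X$ to be the closure of $J(Z^\circ)$ in $\mathfrak X$.**

Each $s_i$ commutes with $\Delta_k$ and is contractive on all but finitely many $Z_k$. Hence $Z^\circ$ and $X$ are $R$-invariant.

Since $z=\sum_k\Delta_kz$ in $Z$, inequality (6.1) gives $|z|_1\le\|Jz\|$. Therefore $J^{-1}$ extends to a contraction $\Sigma:X\to(Z,|\cdot|_1)$, and
$$x(k)=\Delta_k\Sigma x\qquad(x\in X).\tag{6.4}$$
Each $\Delta_k$ is compact, so $X$ is admissible. It is separable, and it is reflexive by Lemma 4(a).

### The upper bound for essential norms

**Lemma 7.** The action of $R$ on $X$ induces a contractive unital homomorphism $\pi:A\to\operatorname{Cal}(X)$.

*Proof.* By (6.1), (6.3) and commutativity,
$$\|\Delta_ke_nz\|_k\le4^k(\varepsilon_{k-1}+\varepsilon_k)|z|_1=9\cdot2^{-k}|z|_1\qquad(k\ge n+2),$$
$$\|\Delta_k(I-e_n)z\|_k\le2\cdot4^k\varepsilon_n|z|_1\qquad(k<n).$$
The first estimate shows that $e_nZ\subset Z^\circ$. It also shows that $Je_n:Z\to\mathfrak X$ is the norm-convergent sum of its coordinate operators, each of which is compact. Thus
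$$U_n=Je_n\Sigma:X\to X$$
is compact.

By (6.4), $(U_nx)(k)=e_n(x(k))$. Hence $N_n=P_{[n,n+1]}U_n$ has norm at most $2$. Summing the two estimates above gives, as operators from $X$ to $\mathfrak X$,
$$\|U_n-P_{n-1}|_X-N_n\|\le6\cdot2^{-n}.$$

Now put
$$K_j=\frac1{n_j}\sum_{l=1}^{n_j}U_{j+2l},\qquad Q_j=\frac1{n_j}\sum_{l=1}^{n_j}(I-P_{j+2l-1}).$$
For $x\in B_X$, the vectors $N_{j+2l}x$ are successive, supported in $[j,\infty)$, and of norm at most $2$. Lemma 2(c) gives
$$\|(I_X-K_j)-Q_j|_X\|\le\frac{12j}{n_j}+6\cdot2^{-j}\longrightarrow0 .$$
The operator $Q_j$ is a contraction whose range is supported in $[j,\infty)$. By (2.2), $\|s_iQ_j\|\le1$ for $j\ge i$. Therefore
$$\limsup_j\|s_i(I_X-K_j)\|\le1 .$$
Since $K_j$ is compact on $X$, every $s_i$ has essential norm at most one on $X$. By rational scaling, every $r\in R$ has essential norm at most $\|r\|$. The resulting $\mathbb F$-algebra homomorphism $R\to\operatorname{Cal}(X)$ extends by continuity to the required $\pi$. ∎

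### The lower bound

**Lemma 8.** For every $\psi\in B_{A^*}$ there is a test pair in $X$ with $f_n(rx_n)\to\psi(r)$ for all $r\in R$.

*Proof.* Put $z_n=4^{-n}\zeta_n\otimes1$. Let $v_n\in\mathfrak X$ be the unit vector with $z_n$ at coordinate $n$ and zeros elsewhere. By Lemma 6(b) and (6.2),
$$\|\Delta_kz_n-v_n(k)\|_k\le\begin{cases}2\cdot4^{k-n}\varepsilon_n,&k\le n,\\ 4^{k-n}(\varepsilon_{k-1}+\varepsilon_k),&k>n.\end{cases}$$
So $z_n\in Z^\circ$ and $\|Jz_n-v_n\|\le12\varepsilon_n$. The vectors $x_n=Jz_n/(1+12\varepsilon_n)$ belong to $B_X$ and satisfy $\|x_n-v_n\|\to0$.

By Lemma 6(a), the formula
$$\phi_n(z)=4^n\int_0^1\zeta_n(u)\,\psi(z(u))\,du$$
defines an element of $B_{Z_n^*}$. It satisfies $\phi_n(rz_n)=\psi(r)$ for all $r\in R$.

Fix an enumeration of $R$. Choose $f_n\in D_n$ with $|f_n(rz_n)-\psi(r)|<1/n$ for the first $n$ elements $r$, and regard $f_n$ as an element of $W^\infty$. Then $(x_n,f_n)$ is the required test pair. ∎

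For $a\in A$, let $T_a\in\mathcal B(X)$ be any representative of $\pi(a)$. The vectors of a test pair are weakly null, so
$$\limsup_k|f_k(Sx_k)|\le\|S+\mathcal K(X)\|\qquad(S\in\mathcal B(X)).\tag{6.5}$$
Apply this to $S=T_a-r$ and let $r\to a$. For any test pair and any $\psi\in B_{A^*}$, we obtain
$$f_k(rx_k)\to\psi(r)\ \text{ for all } r\in R\quad\Longrightarrow\quad f_k(T_ax_k)\to\psi(a).\tag{6.6}$$
Lemma 8, (6.5) and (6.6) give $\|\pi(a)\|\ge|\psi(a)|$ for every $\psi\in B_{A^*}$. Thus $\pi$ is an isometry.

### Surjectivity

Let $T\in\mathcal B(X)$. By Lemma 8, every $\psi\in B_{A^*}$ is the first coordinate of a point of $\mathcal C(T)$.

Apply Proposition 5, adding copies of $(0,0)$ as needed. Applied to $(\psi,t)$ and $-(\psi,t')$, it shows that $\mathcal C(T)$ is the graph of a function $\tau:B_{A^*}\to\mathbb K$. Applied to three points, it shows that
$$\tau(\psi+\psi')=\tau(\psi)+\tau(\psi')$$
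whenever $\psi$, $\psi'$ and $\psi+\psi'$ lie in $B_{A^*}$. We also have $\tau(\lambda\psi)=\lambda\tau(\psi)$ for $|\lambda|\le1$. So $\tau$ extends to a linear functional on $A^*$.

The graph $\mathcal C(T)$ is compact, so $\tau$ is weak\*-continuous on $B_{A^*}$. By the Krein–Šmulian theorem, a linear functional with this property is evaluation at some $a\in A$.

By (6.6), $f_k((T-T_a)x_k)\to0$ for every test pair representing a point of $\mathcal C(T)$. Passing to subsequences, the same holds for every test pair in $X$. The operator $T-T_a$ takes values in the admissible space $X$, so each $P_n(T-T_a)$ is compact. Lemma 4(b) now shows that $T-T_a$ is compact.

Hence $\pi$ is onto, and Theorem A is proved. ∎

## 7. Proof of Theorem C

The nonseparable case below is the $\ell_1$ obstruction of [AA, Problem 2]. In the separable case, we replace their cardinality argument by a rank argument. We use the boundedness theorem [K, Theorem 31.1]: *a well-founded analytic relation on a standard Borel space has countable rank.*

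Let $\Omega$ be the set of finite words over $\mathbb N$. On $\ell_1(\Omega)$, define $S_i\delta_w=\delta_{iw}$ and $T_i\delta_{iw}=\delta_w$, and let $T_i$ annihilate the other unit vectors. Then
$$T_iS_j=\delta_{ij}I,\qquad\|S_i\|=1,\qquad\Big\|\sum_ic_iT_i\Big\|\le\max_i|c_i|\tag{7.1}$$
for all finite scalar sequences $(c_i)$. Let $B$ be the separable closed unital algebra generated by these operators.

An operator $U$ commuting with all $S_i$ and $T_i$ is scalar. Indeed, $T_iU\delta_\emptyset=0$ for every $i$, so $U\delta_\emptyset=\lambda\delta_\emptyset$. Commutation with the $S_i$ then gives $U=\lambda I$.

Put
$$A=C([0,\omega_1];B),$$
and regard $B$ as the subalgebra of constant functions. A continuous map from $[0,\omega_1]$ to a metric space is eventually constant. For $\alpha<\omega_1$, the functions constant on $[\alpha,\omega_1]$ form a separable complemented subspace of $A$. Every separable subspace of $A$ lies in one of these. The indicators of the intervals $[0,\alpha]$ are $1$-separated, so $A$ has density exactly $\aleph_1$.

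By Sobczyk's theorem, every copy of $c_0$ in $A$ is complemented. Since $c_0$ is not complemented in $\ell_\infty$, the space $A$ contains no copy of $\ell_\infty$.

Suppose that $\Phi:A\to\operatorname{Cal}(X)$ is a Banach algebra isomorphism. Choose representatives $\hat S_i,\hat T_i\in\mathcal B(X)$ of $\Phi(S_i),\Phi(T_i)$, with $\sup_i\|\hat S_i\|<\infty$.

**Case 1: $X$ is nonseparable.** Put $C=\|\Phi\|+1$. By (7.1), for each finite sequence $c$ over $\mathbb F$ there is a compact operator $K_c$ with
$$\Big\|\sum_ic_i\hat T_i-K_c\Big\|\le C\max_i|c_i| .$$
The ranges of the countably many compact operators $K_c$ and $\hat T_i\hat S_j-\delta_{ij}I$ lie in a separable closed subspace. Choose $\phi\in X^*$ vanishing on this subspace, and $x_0\in X$ with $\phi(x_0)=1$.

Then $\Theta x=(\phi(\hat T_ix))_i$ defines an operator $X\to\ell_1$ of norm at most $C\|\phi\|$. It maps the bounded sequence $(\hat S_jx_0)$ to the unit vector basis. Thus $\Theta$ has a bounded right inverse, and $X$ contains a complemented copy of $\ell_1$.

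Partition the basis of this copy into infinitely many infinite sets. The diagonal operators that are constant on each set give a copy of $\ell_\infty$ in $\operatorname{Cal}(X)$. This is a contradiction.

**Case 2: $X$ is separable.** With the Borel structure of the strong operator topology, $\mathcal B(X)$ is a standard Borel space, and its algebraic operations are Borel. The set $\mathcal K(X)$ is Borel. Indeed, if $(x_i)$ is dense in $B_X$, then $T$ is compact exactly when
$$\forall m\ \exists n\ \forall i\ \exists j\le n:\quad\|Tx_i-Tx_j\|<1/m .$$

Let $\mathcal P$ be the Borel set of noncompact operators $P$ such that $P^2-P$ and all the commutators $[P,\hat S_i]$ and $[P,\hat T_i]$ are compact. By the description of the commutant above, $P\in\mathcal P$ exactly when $P$ represents $\Phi(1_{O(P)})$ for a nonempty clopen set $O(P)\subset[0,\omega_1]$.

On nonempty finite tuples from $\mathcal P$, define the Borel relation
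$$(Q_1,\dots,Q_{2n})\prec(P_1,\dots,P_n)\iff Q_{2i-1}+Q_{2i}-P_i\in\mathcal K(X)\ \text{ for all }i\le n .$$
It says that each $O(P_i)$ is partitioned into the two nonempty clopen sets $O(Q_{2i-1})$ and $O(Q_{2i})$.

This relation is well-founded. By compactness, an infinite descending chain would give a continuous map from a clopen subset of $[0,\omega_1]$ onto the Cantor set. But every continuous map from such a set to a metric space has countable range.

We claim that, for every $\alpha<\omega_1$, a tuple has rank at least $\alpha$ if each of its clopen sets meets the $\alpha$-th Cantor–Bendixson derivative of $[0,\omega_1]$. Argue by induction on $\alpha$. For $\beta<\alpha$, each of these sets contains at least two points of the $\beta$-th derivative. It can therefore be split into two clopen sets that both meet this derivative. This gives a $\prec$-predecessor of rank at least $\beta$, and proves the claim.

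Every countable derivative of $[0,\omega_1]$ is nonempty. Hence the tuple $(I_X)$ has uncountable rank, contradicting the boundedness theorem. ∎

Together, Theorems A and C show that the least density of a unital Banach algebra that is not a Calkin algebra is exactly $\aleph_1$.

## References

- **[AA]** A. Acuaviva, P. Acuaviva, *Mathematical discovery in the wild: AI-guided proofs in Banach space theory*, arXiv:2607.17388.
- **[AH]** S. A. Argyros, R. G. Haydon, *A hereditarily indecomposable $\mathscr L_\infty$-space that solves the scalar-plus-compact problem*, Acta Math. 206 (2011), 1–54.
- **[AM1]** S. A. Argyros, P. Motakis, *A dual method of constructing hereditarily indecomposable Banach spaces*, arXiv:1504.01564.
- **[AM2]** S. A. Argyros, P. Motakis, *The scalar-plus-compact property in spaces without reflexive subspaces*, arXiv:1608.01962.
- **[AM3]** S. A. Argyros, P. Motakis, *On the complete separation of asymptotic structures in Banach spaces*, arXiv:1902.10092.
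- **[AS]** G. Androulakis, F. Sanacory, *On the "multiple of the inclusion plus compact" problem*, arXiv:math/0701354.
- **[G]** W. T. Gowers, *A remark about the scalar-plus-compact problem*, in Convex Geometric Analysis, MSRI Publ. 34.
- **[GM1]** W. T. Gowers, B. Maurey, *The unconditional basic sequence problem*, J. Amer. Math. Soc. 6 (1993), 851–874.
- **[GM2]** W. T. Gowers, B. Maurey, *Banach spaces with small spaces of operators*, Math. Ann. 307 (1997), 543–568.
- **[HK]** B. Horváth, T. Kania, *Unital Banach algebras not isomorphic to Calkin algebras of separable Banach spaces*, arXiv:2101.09950.
- **[K]** A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
- **[LS1]** R. Liu, J. Shen, *Inverse-limit detection envelopes as Calkin algebras*, arXiv:2609.32330.
- **[LS2]** R. Liu, J. Shen, *Duals of separable Banach spaces as Calkin algebras and universal ideal quotients*, arXiv:2609.32334.
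- **[M]** P. Motakis, *Separable spaces of continuous functions as Calkin algebras*, J. Amer. Math. Soc. 37 (2024); arXiv:2110.10868.
- **[MP]** P. Motakis, D. Puglisi, *The compact operators on $c_0$ as a Calkin algebra*, arXiv:2403.04137.
- **[MPB]** P. Motakis, A. Pelczar-Barwacz, *Reflexive Calkin algebras*, J. Eur. Math. Soc. (2025), doi:10.4171/JEMS/1709.
- **[MPT]** P. Motakis, D. Puglisi, A. Tolias, *Algebras of diagonal operators of the form scalar-plus-compact are Calkin algebras*, arXiv:1711.01340.
- **[MR]** B. Maurey, H. P. Rosenthal, *Normalized weakly null sequence with no unconditional subsequence*, Studia Math. 61 (1977), 77–98.
- **[OS]** E. Odell, Th. Schlumprecht, *On the richness of the set of $p$'s in Krivine's theorem*, Oper. Theory Adv. Appl. 77 (1995), 177–198.
- **[T]** M. Tarbard, *Operators on Banach spaces of Bourgain–Delbaen type*, D.Phil. thesis, Oxford, 2013.
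- **[W]** G. Willis, *The compact approximation property does not imply the approximation property*, Studia Math. 103 (1992), 99–108.
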